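\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{summary*}{Summary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{On dismantlable graphs, expanders, and convex polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $d\ge4$ we construct simple convex $d$-polytopes whose graphs
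form an expander family. This answers a question of G.~Kalai. It
strengthens the theorem of Adiprasito, Lackenby, Souto and Yashfe on
triangulated spheres with expanding dual graphs, and it improves the
$\Omega(N/\log N)$ separator bound of Loiskekoski and Ziegler to the
optimal $\Omega(N)$. The dual simplicial polytopes have bounded vertex
degrees and are inscribed in a sphere, so we also obtain bounded-degree
Delaunay triangulations in $\R^3$ that are expanders. For $d\ge2k+2$
their boundaries can be given Gromov's topological overlap property for
maps to $\R^k$. These results come from a single construction, which
turns any dismantlable graph of bounded degree into an inscribed polytope
with a quasi-isometric graph.
\end{abstract}

\section{Introduction}

\subsection{Motivation and main results}

Our subject is how well connected the graph of a simple polytope of fixed
dimension can be. The following question goes back to Gil Kalai
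\cite{Kalai91,Kalai04}; see also \cite[Section 5]{LZ2}.

\begin{problem}\label{prob:kalai}
Fix $d\ge4$. Is there an infinite family of simple $d$-polytopes whose
graphs are expanders? Equivalently, can the dual graphs of simplicial
$d$-polytopes be expanders?
\end{problem}

\begin{rem}
For $d=3$ there is no such family, by the planar separator theorem
\cite{LT}. Without the word ``simple'' the problem loses its point, since
the graph of a $4$-polytope can be complete.
\end{rem}

Karim Adiprasito, Marc Lackenby, Juan Souto and Geva Yashfe solved the
version of Problem~\ref{prob:kalai} in which convexity is dropped. The
second of the two main theorems of \cite{ALSY} gives, in each dimension at
least $3$, an infinite family of triangulated spheres with bounded vertex
degrees and expanding dual graphs. Our main theorem shows that boundaries
of convex polytopes can serve as these spheres, in the same range of
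dimensions. (Throughout, $d$ is the dimension of the polytope, so its
boundary is a $(d-1)$-sphere.)

\begin{thm}\label{thm:main}
There is an absolute constant $A$, and for each $d\ge4$ a constant
$h_d>0$, such that for every $n\ge1$ some simplicial convex $d$-polytope
$Q_n$ has the following properties.
\begin{enumerate}
\item It has between $2^n$ and $Ad\cdot2^n$ vertices. They lie on the unit
sphere and are in general position.
\item Each vertex belongs to at most $Ad$ edges.
\item The graph and the dual graph of $Q_n$ both have edge expansion at
least $h_d$.
\end{enumerate}
\end{thm}

By (2), the number of faces at a vertex is bounded in terms of $d$. The
bound in (2) is optimal up to the value of $A$, as every vertex of a
$d$-polytope has degree at least $d$. The spheres $\partial Q_n$ are also
shellable, by \cite{BM}. Polarity gives a positive answer to
Problem~\ref{prob:kalai}.

\begin{cor}\label{cor:simple}
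For each $d\ge4$ there is an infinite family of simple $d$-polytopes, with
facets of bounded size, whose graphs are $d$-regular expanders. In a
member of the family with $N$ vertices, every separator has at least
$c_dN$ vertices, where $c_d>0$.
\end{cor}

Stereographic projection gives a Euclidean version.

\begin{cor}\label{cor:delaunay}
For each $d\ge4$ there are arbitrarily large finite sets in $\R^{d-1}$
whose Delaunay triangulations have uniformly bounded vertex degrees, and
for which both the graphs and the dual graphs of these triangulations
form expander families.
\end{cor}

Theorem~\ref{thm:main} comes from a general way of making polytopes out of
graphs. A vertex $v$ of a graph is \emph{dominated} by a neighbor $u$ if
every other neighbor of $v$ is adjacent to $u$. A finite graph is
\emph{dismantlable} if it can be reduced to one vertex by repeatedly
deleting a dominated vertex; these are the cop-win graphs of \cite{NW}.
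They play the role that collapsible $2$-complexes play in \cite{ALSY}.

\begin{thm}\label{thm:construction}
Let $D,k\ge1$ and $d\ge2k+2$, and put $s=(D+1)^k$ and $M=2^{2s+1}d$. Let
$G$ be a dismantlable graph with at least two vertices and with all
degrees at most $D$. Then there is a simplicial $d$-polytope $Q$, with
vertices in general position on the unit sphere, together with a partition
$\{Z_v\}_{v\in V(G)}$ of its vertex set and vertices $x_v\in Z_v$, such
that:
\begin{enumerate}
\item Each $Z_v$ has at most $M$ elements and induces a connected subgraph
of the graph of $Q$.
\item The vertices $x_v,x_w$ are adjacent in $Q$ if and only if $v,w$ are
adjacent in $G$. For every clique $\sigma$ of $G$ with at most $k+1$
vertices, $\{x_v\}_{v\in\sigma}$ is the vertex set of a face of $Q$.
\item If an edge of $Q$ joins $Z_v$ to $Z_w$, then $\dist_G(v,w)\le3$.
\end{enumerate}
In particular, all vertex degrees of $Q$ are at most $(D+1)^3M$, and
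$v\mapsto x_v$ is a quasi-isometry from $G$ to the graph of $Q$, with
constants depending only on $M$.
\end{thm}

\begin{rem}
The hypothesis $d\ge2k+2$ cannot be weakened. The complete graph
$K_{2k+3}$ is dismantlable, and by the van Kampen--Flores theorem the
$k$-skeleton of the $(2k+2)$-simplex does not embed in $S^{2k}$.
\end{rem}

For $k>1$ the construction yields a higher-dimensional form of expansion,
namely the topological overlap property introduced by Gromov.

\begin{thm}\label{thm:overlap}
Let $k\ge1$ and $d\ge2k+2$. There are $\mu>0$ and an infinite family of
inscribed simplicial $d$-polytopes $Q$, with uniformly bounded vertex
degrees and with expanding graphs and dual graphs, such that every
continuous map $\partial Q\to\R^k$ has a fiber that meets at least a
$\mu$-fraction of the facets of $Q$.
\end{thm}

To our knowledge, the best earlier result on Problem~\ref{prob:kalai} is
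due to Lauri Loiskekoski and G\"unter Ziegler. In \cite{LZ1} they
disproved Kalai's conjecture that simple $d$-polytopes with $N$ vertices
have separators of size $O(N^{1-1/(d-1)})$. In \cite{LZ2} they found
simple $4$-polytopes whose smallest separators have size
$\Theta(N/\log N)$, and asked whether $\Omega(N)$ is possible.
Corollary~\ref{cor:delaunay} contrasts with the theorem of Miller, Teng,
Thurston and Vavasis \cite{MTTV} that meshes of bounded aspect ratio have
sublinear separators. Bounded-degree complexes with the overlap property
were constructed in every dimension by Evra and Kaufman \cite{EK}, and
their complexes are an input to Theorem~\ref{thm:overlap}. We do not
address the enumerative problems considered in \cite{ALSY}.

Several of our ingredients are borrowed. The use of a mapping telescope
over a tower of expanding covers, such as the towers of Bilu and Linial
\cite{BL}, is the idea of \cite[Section 9]{ALSY}. The neighborliness of
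the trigonometric moment curve is due to Carath\'eodory and Gale
\cite{Gale}. Adding points one at a time at widely separated scales is
familiar from Shemer's sewing construction \cite{Shemer} and, for
inscribed polytopes, from Gonska and Padrol \cite{GP}. Auxiliary points
were used to make Delaunay triangulations sparse by Bern, Eppstein and
Gilbert \cite{BEG}. The new step, which replaces the handle construction
of \cite{ALSY}, is to remove the unwanted edges at a vertex with
boundedly many auxiliary points while keeping all the prescribed ones.

\subsection{Paper outline and organization}

Section~\ref{sec:prelim} fixes notation and collects facts about
expansion, supporting hyperplanes and the moment curve.
Section~\ref{sec:shield} contains the local geometric step, and
Section~\ref{sec:models} iterates it to prove
Theorem~\ref{thm:construction}. The remaining results are derived in
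Section~\ref{sec:main}. The dismantlable graphs that they require are
built in Section~\ref{sec:telescopes}.

\section{Notation and preliminaries}\label{sec:prelim}

Graphs are finite and simple. The unit sphere of $\R^d$ is $\Sph$. A set
of points of $\R^d$ is in \emph{general position} if no hyperplane
contains $d+1$ of them. We write $X^{\le i}$ for the $i$-skeleton of a
complex or polytope $X$, so that $Q^{\le1}$ is the graph of $Q$. The
\emph{dual graph} of a simplicial polytope has a vertex for each facet and
an edge for each ridge. It is the graph of the polar polytope, which is
simple. Our reference for polytopes is \cite{Ziegler}.

\subsection{Expansion}

The \emph{edge expansion} of a graph $G$ is
\[
h(G)=\min\left\{\frac{|E(S,V(G)\setminus S)|}{|S|}\;:\;
S\subset V(G),\ 0<|S|\le\tfrac12|V(G)|\right\}.
\]
We mostly use the following reformulation: $h(G)\ge\alpha$ if and only if,
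in every $2$-coloring of $V(G)$ with $b$ bichromatic edges, all but at
most $b/\alpha$ vertices have the same color. An \emph{expander family}
consists of arbitrarily large graphs with uniformly bounded degrees and
with $h$ bounded away from $0$. A \emph{separator} of an $N$-vertex graph
is a set of vertices whose complement can be split into two parts, each of
size at most $2N/3$, with no edge between them.

\subsection{Supporting hyperplanes}

\begin{fact}\label{fact:connected}
The vertices of a polytope that lie in a given open half-space induce a
connected subgraph of its graph. The facets of a simplicial polytope that
contain a given vertex induce a connected subgraph of its dual graph.
\end{fact}

Both statements are standard. For the first, let the half-space be
$\{\ell<0\}$. From every vertex, an edge path along which $\ell$ decreases
leads to the face on which $\ell$ is minimal, and the graph of that face
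is connected. The subgraph in the second statement is the graph of a facet
of the polar polytope.

Our point sets will be put in general position only at the very end. Until
then we use the following substitute for adjacency.

\begin{defn}
Let $Z\subset\R^d$ be finite. Two distinct points $a,b\in Z$ are \emph{in
contact in $Z$} if some affine function on $\R^d$, not identically zero,
is nonnegative on $Z$ and vanishes at $a$ and $b$.
\end{defn}

The ends of an edge of $\operatorname{conv}Z$ are in contact. Adding
points to $Z$ cannot create a contact between two old points.

\begin{lem}\label{lem:contact}
Let $a,b\in Z$ be distinct and not in contact in $Z$. There is $\eta>0$
with the following property. If a finite set $Z'$ has a point within
$\eta$ of each point of $Z$, and $a',b'\in Z'$ are within $\eta$ of $a,b$
respectively, then $a',b'$ are not in contact in $Z'$.
\end{lem}

\begin{proof}
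Otherwise there is a sequence of counterexamples with $\eta\to0$. Scale
the affine functions that witness the contacts so that their coefficient
vectors have norm $1$, and pass to a convergent subsequence. The limit is
a nonzero affine function that is nonnegative on $Z$ and vanishes at $a$
and $b$, a contradiction.
\end{proof}

\subsection{The trigonometric moment curve}

Fix $k\ge1$ and $d\ge2k+2$. For $t\in\R/2\pi\mathbb{Z}$ let
\[
\gamma(t)=\frac{1}{\sqrt{k+1}}
\bigl(\cos t,\sin t,\ldots,\cos(k+1)t,\sin(k+1)t,0,\ldots,0\bigr)\in\Sph .
\]
This is a smooth embedding of the circle, and we call its image $\Gamma$.
Given $\mathbf t=(t_0,\ldots,t_k)$, with repeated entries allowed, the
product $\prod_j(1-\cos(t-t_j))$ is a trigonometric polynomial in $t$ of
degree $k+1$. Hence there is a unique affine function $\ell_{\mathbf t}$
on $\R^d$ that depends only on the first $2k+2$ coordinates and satisfies
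\[
\ell_{\mathbf t}(\gamma(t))=\prod_{j=0}^k\bigl(1-\cos(t-t_j)\bigr).
\]
The next fact can be read off from this formula.

\begin{fact}\label{fact:curve}
The functions $\ell_{\mathbf t}$ have the following properties.
\begin{enumerate}
\item $\ell_{\mathbf t}$ depends continuously and symmetrically on
$t_0,\ldots,t_k$.
\item $\ell_{\mathbf t}$ is positive on
$\Gamma\setminus\{\gamma(t_0),\ldots,\gamma(t_k)\}$.
\item $\ell_{\mathbf t}$ vanishes on the tangent line to $\Gamma$ at each
$\gamma(t_j)$.
\end{enumerate}
\end{fact}

In particular, any set of at most $k+1$ points of $\Gamma$ is affinely
independent: for each of its points there is an affine function that is
nonzero there and vanishes at the others.

\section{Shielding a point of the curve}\label{sec:shield}

Any two points of $\Gamma$ span an edge of the convex hull of $\Gamma$, so
our task is to destroy edges. In this section we surround a point
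$x\in\Gamma$ by a few nearby points that cut off its contacts with a given
finite set $B$, without crossing certain prescribed hyperplanes. What
matters is that the number of new points does not depend on $B$.

\begin{lem}\label{lem:sandwich}
Let $W$ be a Euclidean space of dimension $p$, and let $g_1,\ldots,g_s$ be
affine functions on $W$, all positive on a nonempty finite set $B$. Then
there is a $p$-polytope $S\subset W$ with at most $2^{2s+1}(p+1)$ vertices
such that $B$ lies in the interior of $S$ and all $g_j$ are positive on
$S$.
\end{lem}

\begin{proof}
Let $E$ be the span of the gradients of the $g_j$, so that $\dim E\le s$
and each $g_j$ factors through the orthogonal projection to $E$. Take
full-dimensional simplices $\Delta_1\subset E$ and
$\Delta_2\subset E^\perp$ whose interiors contain the respective
projections of $B$. (In a zero-dimensional space, such a simplex is the
whole space.) Take $c>0$ smaller than all values of the $g_j$ on $B$. The
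polytope $S_1=\Delta_1\cap\bigcap_j\{g_j\ge c\}$ has at most $2s+1$
facets. A vertex is determined by the set of facets containing it, so
$S_1$ has at most $2^{2s+1}$ vertices. Put $S=S_1\times\Delta_2$.
\end{proof}

\begin{prop}\label{prop:shield}
Let $x=\gamma(t)$ and let $U$ be an open neighborhood of $x$ in $\Sph$.
Let $\ell_1,\ldots,\ell_s$, with $s\ge1$, be affine functions that vanish
on the tangent line to $\Gamma$ at $x$ and are positive on a nonempty
finite set $B\subset\Sph$. Then there are a set
$Y\subset U\setminus\{x\}$ with $d-1\le|Y|\le2^{2s+1}(d-1)$ and an affine
function $m$ such that, for all sufficiently small $\eps>0$:
\begin{enumerate}
\item Each $\ell_j$ is positive on $Y$.
\item The function $m$ vanishes on $Y\cup\{x\}$, and is positive on
$\Sph\setminus U$ and at $\gamma(t+\eps)$.
\item Every nonzero affine function that vanishes at $x$ and is
nonnegative on $Y\cup\{\gamma(t+\eps)\}$ is positive on $B$.
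\end{enumerate}
\end{prop}

The idea is to send $x$ to infinity. The conditions $\ell_j>0$ then
describe a vertical prism, and we enclose $B$ in a very tall pyramid whose
base lies in this prism and whose apex lies on the curve.

\begin{proof}
Stereographic projection from $x$ is the homeomorphism
\[
\psi:\Sph\setminus\{x\}\to x^\perp,\qquad
\psi(z)=\frac{z-\langle z,x\rangle x}{1-\langle z,x\rangle}.
\]
It satisfies $z-x=(1-\langle z,x\rangle)(\psi(z)-x)$. Therefore, if an
affine function $\ell$ vanishes at $x$ and $\hat\ell$ denotes its
restriction to $x^\perp$, then
\[
\ell(z)=(1-\langle z,x\rangle)\,\hat\ell(\psi(z))
\qquad\text{for all }z\in\Sph\setminus\{x\}.
\]
So $\ell(z)$ and $\hat\ell(\psi(z))$ have the same sign. Since
$x\notin x^\perp$, the map $\ell\mapsto\hat\ell$ is a linear bijection
from the affine functions vanishing at $x$ to the affine functions on
$x^\perp$.

Write $\gamma'(t)=ce$ with $c>0$ and $|e|=1$. Decompose $x^\perp$
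orthogonally as $W\oplus\R e$, where $\dim W=d-2$, and write $(w,r)$ for
$w+re$. Each $\ell_j$ vanishes on $x+\R e$, so $\hat\ell_j(w,r)$ does not
depend on $r$. Note that $x\notin B$, because $\ell_1(x)=0$. By
Lemma~\ref{lem:sandwich} there is a $(d-2)$-polytope $S\subset W$ with at
most $2^{2s+1}(d-1)$ vertices, on which all $\hat\ell_j$ are positive, and
whose interior contains the $W$-components of the points of $\psi(B)$.

The set $B\cup(\Sph\setminus U)$ is compact and avoids $x$, so its image
under $\psi$ lies in $\{|r|<R\}$ for some $R>0$. Define $Y$ and $m$ by
\[
\psi(Y)=\{(w,-R): w\text{ is a vertex of }S\},\qquad
m(x)=0,\qquad \hat m(w,r)=r+R .
\]
Then $Y\subset U\setminus\{x\}$, the bounds on $|Y|$ hold, and so does
(1). Also $m$ vanishes on $Y\cup\{x\}$ and is positive on
$\Sph\setminus U$.

Next write $\psi(\gamma(t+\eps))=(w_\eps,r_\eps)$. We have
$\gamma(t+\eps)=x+c\eps e+O(\eps^2)$ and
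\[
1-\langle\gamma(t+\eps),x\rangle=\tfrac12|\gamma(t+\eps)-x|^2
=\tfrac12c^2\eps^2+O(\eps^3).
\]
The $W$-component of $\gamma(t+\eps)$ is $O(\eps^2)$ and its $e$-component
is $c\eps+O(\eps^2)$. Hence, as $\eps$ decreases to $0$, the point
$w_\eps$ stays bounded and $r_\eps\to+\infty$. In particular
$m(\gamma(t+\eps))>0$ for small $\eps>0$, which completes (2).

For (3), let $P_\eps\subset x^\perp$ be the pyramid with base
$S\times\{-R\}$ and apex $(w_\eps,r_\eps)$. Let $(w,r)\in\psi(B)$ and put
$\lambda=(r+R)/(r_\eps+R)$. For small $\eps$ we have $0<\lambda<1$ and
\[
(w,r)=\lambda\,(w_\eps,r_\eps)+(1-\lambda)
\left(\frac{w-\lambda w_\eps}{1-\lambda},\,-R\right).
\]
As $\eps\to0$ we have $\lambda\to0$, so $(w-\lambda w_\eps)/(1-\lambda)$
tends to $w$, which is interior to $S$. Thus $\psi(B)$ lies in the
interior of $P_\eps$ for all small $\eps$. If $\ell$ is as in (3), then
$\hat\ell$ is a nonzero affine function on $x^\perp$ that is nonnegative
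at the vertices of the full-dimensional polytope $P_\eps$. It is therefore
positive in the interior of $P_\eps$, and so $\ell$ is positive on $B$.
\end{proof}

\section{Polytopes with controlled graphs}\label{sec:models}

Here we prove Theorem~\ref{thm:construction}. The numbers $D,k,d,s,M$ are
as in its statement, and all graphs in this section have degrees at most
$D$.

\begin{summary*}
We run the dismantling of $G$ backwards. When a vertex $v$ dominated by
$u$ is added, we place $x_v$ on $\Gamma$ very close to $x_u$. By
domination, the hyperplanes that should support the new faces are close to
hyperplanes that already support old ones. The new point may also inherit
unwanted contacts from $x_u$, and these would accumulate from one
generation to the next. We remove them at once with
Proposition~\ref{prop:shield}. The auxiliary points used for this do
inherit contacts from $x_u$, but no later point is placed next to an
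auxiliary point, so the inheritance stops there.
\end{summary*}

\subsection{Models of graphs}

A \emph{clique tuple} of $G$ is a tuple $\tau=(w_0,\ldots,w_k)$ of
vertices, any two of which are equal or adjacent. Once a parameter $t_v$
has been assigned to each vertex, we abbreviate
$\ell_\tau=\ell_{(t_{w_0},\ldots,t_{w_k})}$.

\begin{defn}
Consider pairwise disjoint sets $Z_v\subset\Sph$, for $v\in V(G)$, each of
size at most $M$ and each with a distinguished point
$x_v=\gamma(t_v)\in Z_v$. Let $Z$ be their union. We call the points $x_v$
\emph{principal}. An \emph{anchor of $v$} is an affine function $m$ such
that
\[
m(x_v)=0,\qquad m\ge0\text{ on }Z_v,\qquad m>0\text{ on }Z\setminus Z_v,
\]
and $m(\gamma(t_v+\delta))>0$ for all sufficiently small $\delta>0$. These
data form a \emph{model} of $G$ if:
\begin{enumerate}
\item[(A)] For every clique tuple $\tau$, the function $\ell_\tau$ is
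positive on $Z\setminus\Gamma$.
\item[(B)] Every point of $Z_v$ is a zero of some anchor of $v$.
\item[(C)] If $a\in Z_v$ and $b\in Z_w$ are in contact in $Z$, and exactly
$j$ of the two points are principal, then $\dist_G(v,w)\le3-j$.
\end{enumerate}
\end{defn}

Condition (A) will produce the prescribed faces, (B) will make each $Z_v$
connected, and (C) will exclude long edges.

\begin{prop}\label{prop:step}
Suppose that $v$ is dominated by $u$ in $G$. Then every model of $G-v$
extends to a model of $G$ in which $|Z_v|\ge d+1$.
\end{prop}

\begin{proof}
Let $Z$ be the point set of the given model. We call its points
\emph{old}, and we fix finitely many \emph{old anchors} that witness (B).
A clique tuple of $G$ is \emph{new} if it contains $v$, and \emph{old}
otherwise. Applying Lemma~\ref{lem:contact} to $x_u$ and each other old
point not in contact with it, we find an open neighborhood $U_0$ of $x_u$
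in $\Sph$ with this property:
\begin{itemize}
\item[($\star$)] If $Z'\supset Z$ is finite, and a point of $Z'\cap U_0$
is in contact in $Z'$ with $b\in Z\setminus\{x_u\}$, then $x_u$ and $b$
are in contact in $Z$.
\end{itemize}
We choose $Z_v\subset U_0$ in three steps.

\medskip\noindent\textbf{Step 1: the principal point.}
Put $t_v=t_u+\delta$ and $x_v=\gamma(t_v)$. For small $\delta>0$ the
following hold.
\begin{enumerate}
\item[(i)] $x_v\in U_0\setminus Z$.
\item[(ii)] Every old anchor is positive at $x_v$. For an anchor of $u$
this is part of the definition. An anchor of any other vertex is positive
at $x_u$, and hence near $x_u$.
\item[(iii)] For every new tuple $\tau$, the function $\ell_\tau$ is
positive on $Z\setminus\Gamma$. Indeed, let $\tau'$ be obtained from
$\tau$ by replacing each occurrence of $v$ by $u$. Since $u$ dominates
$v$, this is a clique tuple of $G-v$. So $\ell_{\tau'}$ is positive on the
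finite set $Z\setminus\Gamma$, and $\ell_\tau\to\ell_{\tau'}$ as
$\delta\to0$.
\end{enumerate}
Fix such a $\delta$.

\medskip\noindent\textbf{Step 2: the shield.}
For an old tuple $\tau$ we have $\ell_\tau(x_v)>0$, by (i) and
Fact~\ref{fact:curve}(2). Using (i) and (ii), choose an open neighborhood
$U\subset U_0\setminus Z$ of $x_v$ on which all old anchors, and the
functions $\ell_\tau$ of all old tuples, are positive. Let
\[
B=\{z_0\}\cup\bigl(Z\setminus\{x_w: w\text{ is adjacent to }v\}\bigr),
\]
where $z_0$ is any point of $\Gamma\setminus(Z\cup\{x_v\})$, included only
to make $B$ nonempty.

By symmetry, the new tuples give at most $(D+1)^k=s$ distinct functions
$\ell_\tau$. Each vanishes on the tangent line to $\Gamma$ at $x_v$. Each
is positive on $B\setminus\Gamma$ by (iii). Each is also positive on
$B\cap\Gamma$ by Fact~\ref{fact:curve}(2), since the entries of a new
tuple are $v$ and neighbors of $v$. Apply Proposition~\ref{prop:shield} to
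$x_v$, $U$, $B$ and these functions. We obtain a set $Y\subset U$ and an
affine function $m$.

\medskip\noindent\textbf{Step 3: the apex.}
The function $\ell_{(t_v,\ldots,t_v)}$ belongs to the new tuple
$(v,\ldots,v)$. It is positive on $Z\setminus\Gamma$ by (iii), on
$Z\cap\Gamma$ because $x_v\notin Z$, and on $Y$ by
Proposition~\ref{prop:shield}(1). Choose $\eps>0$ so small that the
conclusions of Proposition~\ref{prop:shield} hold, that the point
$x^+=\gamma(t_v+\eps)$ lies in $U$, and that
\[
m^+=\ell_{(t_v+\eps,\,t_v,\ldots,\,t_v)}
\]
is still positive on $Z\cup Y$. Define
\[
Z_v=Y\cup\{x_v,x^+\}\subset U,\qquad Z'=Z\cup Z_v .
\]
Since $m(x^+)>0$, the point $x^+$ is not in $Y\cup\{x_v\}$. Hence
$d+1\le|Z_v|\le2^{2s+1}(d-1)+2\le M$.

\medskip
It remains to check the three conditions for $Z'$.

(A). For an old tuple, $\ell_\tau$ is positive on $Z\setminus\Gamma$ by
assumption, and on $Z_v$ by the choice of $U$. For a new tuple,
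$\ell_\tau$ is positive on $Z\setminus\Gamma$ by (iii), and on
$Z_v\setminus\Gamma\subset Y$ by Proposition~\ref{prop:shield}(1).

(B). The old anchors are positive on $U\supset Z_v$, so they remain
anchors. As $Z\subset\Sph\setminus U$, Proposition~\ref{prop:shield}(2)
shows that $m$ is an anchor of $v$ that vanishes on $Y\cup\{x_v\}$. The
function $m^+$ vanishes at $x^+$ and, because $k\ge1$, also at $x_v$. It
is positive on $Z\cup Y$ and on $\Gamma\setminus\{x_v,x^+\}$. So it is an
anchor of $v$ that vanishes at $x^+$.

(C). Let $a,b$ be in contact in $Z'$, with exactly $j$ of them principal.
If both are old, they are in contact in $Z$, and the bound holds because
distances in $G$ are at most those in $G-v$. If both lie in $Z_v$ there is
nothing to prove. So assume that $a\in Z_v$ and that $b\in Z_w$ is old.

Suppose first that $a=x_v$. An affine function witnessing the contact is
nonnegative on $Y\cup\{x^+\}$ and vanishes at $x_v$ and $b$. By
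Proposition~\ref{prop:shield}(3), $b\notin B$. Thus $w$ is adjacent to
$v$, and $\dist_G(v,w)=1\le3-j$.

Suppose now that $a$ is not principal. If $b=x_u$, then again
$\dist_G(v,w)=1$. Otherwise ($\star$) shows that $x_u$ and $b$ are in
contact in $Z$. Exactly $j+1$ of these two points are principal, so
$\dist_G(u,w)\le2-j$. Since $v$ is adjacent to $u$, we get
$\dist_G(v,w)\le3-j$.
\end{proof}

\subsection{From models to polytopes}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
The one-vertex graph has the model $\{\gamma(0)\}$, with anchor
$\ell_{(0,\ldots,0)}$. By Proposition~\ref{prop:step} and induction, $G$
has a model whose point set $Z$ has more than $d$ points.

Move each $z\in Z$ to a nearby point $\tilde z\in\Sph$, so that the new
points are distinct and in general position. This is possible because
finitely many hyperplanes cannot cover a nonempty open subset of $\Sph$.
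Let $Q$ be the convex hull of the new points. It is a simplicial
$d$-polytope, and each $\tilde z$ is a vertex, since all the points lie on
$\Sph$. We show that if the perturbation is small enough, then the sets
$\tilde Z_v$ and the points $\tilde x_v$ have properties (1)--(3).

By Lemma~\ref{lem:contact}, if $\tilde a\tilde b$ is an edge of $Q$, then
$a,b$ are in contact in $Z$. Condition (C) now gives (3). It also shows
that $\tilde x_v$ and $\tilde x_w$ can be adjacent only if $v$ and $w$
are.

Let $\sigma$ be a nonempty clique with at most $k+1$ vertices, and list it
as a clique tuple $\tau$, repeating entries if necessary. By (A) and
Fact~\ref{fact:curve}, the function $\ell_\tau$ vanishes on
$\{x_v\}_{v\in\sigma}$ and is positive on the rest of $Z$. The points
$x_v$, $v\in\sigma$, are affinely independent. Hence some affine function
close to $\ell_\tau$ vanishes on $\{\tilde x_v\}_{v\in\sigma}$, and it is
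positive at all other vertices of $Q$. So these points span a face. As
$k\ge1$, this applies to every edge of $G$, and (2) follows.

Finally, let $m$ be one of finitely many anchors of $v$ that witness (B),
and let $F\subset Z_v$ be its zero set in $Z$. Choose $c>0$ with $m>c$ on
$Z\setminus F$. The vertices of $Q$ in the open half-space $\{m<c\}$ are
exactly the points of $\tilde F$, so $\tilde F$ induces a connected
subgraph by Fact~\ref{fact:connected}. These sets $\tilde F$ cover
$\tilde Z_v$ and all contain $\tilde x_v$, which proves (1).

The degree bound follows from (1) and (3), since a ball of radius $3$ in
$G$ has at most $(D+1)^3$ vertices. By (1), every vertex of $Q$ is within
distance $M$ of some $\tilde x_v$. By (2) and (3),
\[
\tfrac13\dist_G(v,w)\le\dist_{Q^{\le1}}(\tilde x_v,\tilde x_w)
\le\dist_G(v,w),
\]
so $v\mapsto\tilde x_v$ is a quasi-isometry.
\end{proof}

\section{Expanders and convex polytopes}\label{sec:main}

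To deduce the remaining results we transfer expansion from $G$ to the
graph of $Q$, and from there to the dual graph.

\begin{prop}\label{prop:transfer}
Let $G$ and $Q$ be as in Theorem~\ref{thm:construction}, and suppose that
$h(G)\ge\alpha>0$. Then the graph and the dual graph of $Q$ have edge
expansion bounded below by a positive constant that depends only on
$D,k,d,\alpha$.
\end{prop}

\begin{proof}
Take a $2$-coloring of the vertices of $Q$ with $b$ bichromatic edges. The
vertices $x_v$ span a copy of $G$, so all but at most $b/\alpha$ of them
have one color, say red. The sets $Z_v$ are disjoint and connected, so at
most $b$ of them contain both colors. Thus at most $M(1+1/\alpha)b$
vertices of $Q$ are not red, and
\[
h(Q^{\le1})\ge\beta:=\frac{1}{M(1+1/\alpha)} .
\]

Let $L=(D+1)^3M$. Each vertex of $Q$ has degree at most $L$, and so lies
in at most $\binom{L}{d-1}$ facets. Take a $2$-coloring of the facets with
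$b$ bichromatic edges in the dual graph. Call a vertex of $Q$ \emph{mixed}
if it lies in facets of both colors. By Fact~\ref{fact:connected}, a mixed
vertex lies in a ridge between two facets of different colors. Hence at
most $(d-1)b$ vertices are mixed.

Give each vertex the color of some facet containing it. Adjacent vertices
share a facet, so every bichromatic edge of $Q^{\le1}$ has a mixed end.
There are thus at most $L(d-1)b$ such edges, and all but at most
$L(d-1)b/\beta$ vertices have one color, say red. Every vertex of a facet
that is not red is either mixed or not red. The number of facets that are
not red is therefore at most
\[
\binom{L}{d-1}(d-1)\left(1+\frac{L}{\beta}\right)b . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:dismantlable} below provides dismantlable graphs $T_n$
with $6\cdot2^n-5$ vertices, whose degrees are at most an absolute
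constant $D$ and whose edge expansion is at least an absolute positive
constant. Apply Theorem~\ref{thm:construction} to $T_n$ with $k=1$, so
that $M=2^{2D+3}d$. The resulting polytope $Q_n$ has between $|V(T_n)|$
and $M|V(T_n)|$ vertices, each of degree at most $(D+1)^3M$. This gives
(1) and (2), and Proposition~\ref{prop:transfer} gives (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
The polar of $Q_n$ with respect to an interior point is simple, and its
graph is the dual graph of $Q_n$. Its facets correspond to the vertex
stars of $Q_n$, so they have bounded size. Let $N$ be its number of
vertices, and let $C$ be a separator with parts $S_1,S_2$, where
$|S_1|\le|S_2|$. Then $h_d|S_1|\le d|C|$ and $|S_1|+|C|\ge N/3$. Hence
$|C|\ge N/(3+3d/h_d)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:delaunay}]
Choose a vertex $z$ of $Q_n$ and project the other vertices
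stereographically from $z$ to $\R^{d-1}$. Caps of $\Sph$ that avoid $z$
become balls. So the facets of $Q_n$ that avoid $z$ become the maximal
simplices of the Delaunay triangulation of the projected points (see
\cite{Brown}), which is unique by general position. Every face of $Q_n$
that avoids $z$ lies in a facet that avoids $z$. The graph of the
triangulation is therefore $Q_n^{\le1}-z$, and its dual graph is obtained
from that of $Q_n$ by deleting the facets that contain $z$. Both are
connected, because the triangulated region is convex.

In each case we have passed from a graph with edge expansion at least
$h_d$ to a connected induced subgraph, losing at most $K$ edges for some
$K=K(d)$. Let $S$ be a nonempty set of at most half the remaining
vertices, with $b$ boundary edges in the subgraph. Then $b\ge1$, and so
$h_d|S|\le b+K\le(1+K)b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:overlap}]
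Take the graphs $T_n$ and the complexes $X_n$ of
Theorem~\ref{thm:dismantlable-overlap} below, and let $Q_n$ be the
polytope that Theorem~\ref{thm:construction} assigns to $T_n$ for the
given $k$ and $d$. Its vertex degrees are bounded independently of $n$,
and its graph and dual graph expand by Proposition~\ref{prop:transfer}.
The faces of $X_n$ are cliques of $T_n$ with at most $k+1$ vertices, so
$X_n$ is a subcomplex of $\partial Q_n$.

Let $\varphi:\partial Q_n\to\R^k$ be continuous. Since $X_n$ is pure, it
has at least $|V(X_n)|/(k+1)$ faces of dimension $k$, and some fiber of
$\varphi$ meets a $\mu_0$-fraction of them. Each $k$-face lies in a facet
of $Q_n$, and each facet has $\binom{d}{k+1}$ faces of dimension $k$. So
this fiber meets at least
\[
\frac{\mu_0\,|V(X_n)|}{(k+1)\binom{d}{k+1}}
\]
facets. On the other hand, $Q_n$ has at most $2M|V(X_n)|$ vertices, each
of which lies in a bounded number of facets. The displayed number is
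therefore at least a fixed positive fraction of the number of facets.
\end{proof}

\section{Dismantlable graphs with large expansion}\label{sec:telescopes}

The graphs used above are the $1$-skeleta of the mapping telescopes of
\cite[Section 9]{ALSY}, with diagonals added to make them dismantlable.

\subsection{Dismantlability and expansion of telescopes}

\begin{defn}
A \emph{$C$-bounded tower} is a sequence of graphs $H_0,H_1,\ldots$ on
disjoint vertex sets $V_0,V_1,\ldots$, together with maps
$f:V_i\to V_{i-1}$ for $i\ge1$, such that:
\begin{enumerate}
\item $H_0$ is a single vertex, and $|V_i|\ge2|V_{i-1}|$ for all $i\ge1$.
\item The map $f$ sends adjacent vertices to equal or adjacent vertices.
\item Each vertex of $H_i$ has at most $C$ neighbors in $H_i$ and at most
$C$ preimages under $f$.
\end{enumerate}
Its $n$-th \emph{telescope} $T_n$ is obtained from
$H_0\sqcup\cdots\sqcup H_n$ by joining each $v\in V_i$, for $1\le i\le n$,
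to $f(v)$ and to all neighbors of $f(v)$ in $H_{i-1}$.
\end{defn}

Condition (1) implies that $\sum_{i<j}|V_i|\le|V_j|$ for all $j$.

\begin{claim}\label{claim:dismantlable}
The graph $T_n$ is dismantlable, and its degrees are at most $C^2+3C+1$.
\end{claim}

\begin{proof}
A vertex of $V_i$ has at most $C$ neighbors in $V_i$, at most $C+1$ in
$V_{i-1}$, and at most $C(C+1)$ in $V_{i+1}$.

Let $n\ge1$ and $v\in V_n$. We check that $f(v)$ dominates $v$ in $T_n$.
A neighbor of $v$ in $V_{n-1}$ is equal or adjacent to $f(v)$ by
definition. If $w$ is a neighbor of $v$ in $V_n$, then $f(v)$ is equal or
adjacent to $f(w)$, so $w$ is joined to $f(v)$. This domination persists
when other vertices of $V_n$ are deleted. We can thus delete the vertices
of $V_n$ one at a time, which leaves $T_{n-1}$, and continue down to the
single vertex $T_0$.
\end{proof}

The next proposition is essentially the expansion estimate of
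\cite[Section 9]{ALSY}. We give a short proof.

\begin{prop}\label{prop:telescope}
If $h(H_i)\ge\alpha>0$ for all $i\ge1$, then
$h(T_n)\ge\alpha/(C+1+\alpha)$ for all $n\ge1$.
\end{prop}

\begin{proof}
Take a $2$-coloring of $T_n$ with $b$ bichromatic edges. Let $c_i$ be a
most frequent color in $V_i$, and let $a_i$ be the number of vertices of
$V_i$ with the other color. Then $a_0=0$, and the expansion of the $H_i$
gives $\sum_ia_i\le b/\alpha$. If all $c_i$ agree, we are done.

Otherwise let $j$ be the largest index with $c_j\ne c_{j-1}$. For each
$v\in V_j$, either $v$ does not have color $c_j$, or $f(v)$ does not have
color $c_{j-1}$, or the edge from $v$ to $f(v)$ is bichromatic. Hence
\[
|V_j|\le a_j+Ca_{j-1}+b\le(C/\alpha+1)\,b .
\]
The number of vertices of $T_n$ whose color is not $c_n$ is then at most
\[
\sum_{i\ge j}a_i+\sum_{i<j}|V_i|\le\frac b\alpha+|V_j|
\le\frac{C+1+\alpha}{\alpha}\,b . \qedhere
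\]
\end{proof}

\subsection{Two expanding families of dismantlable graphs}

\begin{thm}\label{thm:dismantlable}
There is an expander family of dismantlable graphs $T_n$, $n\ge1$, in
which $T_n$ has $6\cdot2^n-5$ vertices.
\end{thm}

\begin{proof}
Marcus, Spielman and Srivastava \cite{MSS} proved that every $3$-regular
bipartite graph whose second largest eigenvalue is at most $2\sqrt2$ has a
$2$-sheeted cover with the same property. Start from $H_1=K_{3,3}$, and
let $H_{i+1}$ be such a cover of $H_i$. Then $|V_i|=3\cdot2^i$ for
$i\ge1$. The standard bound $h\ge(3-\lambda_2)/2$ for $3$-regular graphs
\cite{AM} gives $h(H_i)\ge(3-2\sqrt2)/2>0$. Together with a one-vertex
graph $H_0$, these graphs form a $6$-bounded tower. Now apply
Claim~\ref{claim:dismantlable} and Proposition~\ref{prop:telescope}.
\end{proof}

A pure $k$-dimensional complex $X$ has the \emph{$\mu$-overlap property}
if every continuous map $X\to\R^k$ has a fiber that meets at least a
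$\mu$-fraction of the $k$-faces. The following known results are needed
only for Theorem~\ref{thm:overlap}.

\begin{fact}\label{fact:ramanujan}
Let $k\ge1$, and let $q$ be a prime power that is large enough in terms of
$k$. Let $\mathcal B$ be the $(k+1)$-dimensional Bruhat--Tits building of
$\mathrm{PGL}_{k+2}(\mathbb F_q((y)))$, and let
$R=\mathbb F_q[y,1/y,1/(1+y)]$.
\begin{enumerate}
\item \textup{(Lubotzky, Samuels and Vishne \cite{LSV}.)} For some $p$
there is a group $\Lambda\le\mathrm{GL}_p(R)$, the Cartwright--Steger
lattice, that acts on $\mathcal B$ and is simply transitive on its
vertices. For each nonzero proper ideal $I\subset R$, the quotient of
$\mathcal B$ by the congruence subgroup
$\Lambda(I)=\ker(\Lambda\to\mathrm{GL}_p(R/I))$ is a finite Ramanujan
complex.
\item \textup{(Evra and Kaufman \cite[Corollary 1.12]{EK}.)} There is
$\mu_0=\mu_0(k,q)>0$ such that the $k$-skeleta of these Ramanujan
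complexes have the $\mu_0$-overlap property. They are also cosystolic
expanders with constants depending only on $k$ and $q$. In particular,
their graphs, being connected, have edge expansion bounded away from $0$.
\end{enumerate}
\end{fact}

\begin{thm}\label{thm:dismantlable-overlap}
For each $k\ge1$ there are $\mu_0>0$, an expander family of dismantlable
graphs $T_n$, and pure $k$-dimensional simplicial complexes $X_n$ with the
$\mu_0$-overlap property, such that $X_n^{\le1}$ is a subgraph of $T_n$
and $|V(T_n)|\le2|V(X_n)|$.
\end{thm}

\begin{proof}
Use the notation of Fact~\ref{fact:ramanujan}, and fix a maximal ideal
$\mathfrak m\subset R$. The groups $\Lambda(\mathfrak m^j)$ form a
decreasing chain of finite-index normal subgroups of $\Lambda$ with
trivial intersection. Since $R$ is a principal ideal domain, each has
index at most $|R/\mathfrak m|^{p^2}$ in the previous one.

Only finitely many elements of $\Lambda$ move a given vertex of
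$\mathcal B$ by distance at most $3$. For large $j$, none of these except
the identity lies in $\Lambda(\mathfrak m^j)$. By normality and
transitivity, every nontrivial element of $\Lambda(\mathfrak m^j)$ then
moves every vertex by more than $3$. So the quotient is a simplicial
complex covered by $\mathcal B$.

Discard the finitely many initial terms of the chain, and any repetitions.
Let $X_1,X_2,\ldots$ be the $k$-skeleta of the remaining quotients. Their
vertex degrees are those of $\mathcal B$, and each $X_{i+1}$ covers $X_i$
with between $2$ and $|R/\mathfrak m|^{p^2}$ sheets. The graphs
$H_i=X_i^{\le1}$, preceded by a one-vertex graph, therefore form a
$C$-bounded tower for some $C$. By Fact~\ref{fact:ramanujan}(2),
Claim~\ref{claim:dismantlable} and Proposition~\ref{prop:telescope}, its
telescopes $T_n$ and the complexes $X_n$ have the stated properties.
\end{proof}

\end{document}
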